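\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title{Smoothness of the singular set at cylindrical tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the set of points where a minimal hypersurface has a unique, multiplicity one tangent cone $C\times\R^k$, with $C$ a strictly stable and strictly minimizing cone with an isolated singularity. We show that this set is $C^\infty$-rectifiable, and that outside of a subset of dimension at most $k-1$ it is covered by countably many $C^l$ submanifolds of dimension $k$, for every $l$. No symmetry or integrability is assumed, and the ambient metric need only be smooth. We also show, in any codimension and for arbitrary regular cross sections of dimension at least three, that a topological manifold of singular points along which the blowups converge locally uniformly to cylinders is smooth.
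\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $q$ be a singular point of a minimal hypersurface $M$. The tangent cones at $q$ describe $M$ to first order, and one would like to know what they imply about the singular set near $q$. If some tangent cone has multiplicity one and an isolated singularity, then $q$ is an isolated singular point, by Allard--Almgren~\cite{AA81} and Simon~\cite{Sim83}. Singular sets of positive dimension lead instead to cylindrical cones $C\times\R^k$. For an area minimizing hypersurface of dimension $d$, Simon~\cite{Sim95} proved that the singular set is countably $(d-7)$-rectifiable, and that at $\mathcal{H}^{d-7}$-almost every singular point there is a unique tangent cone, of the form $C\times \R^{d-7}$. Naber--Valtorta~\cite{NV20} proved the rectifiability of all strata of a stationary varifold.

A cylindrical tangent cone does not determine the nearby singular set. For every strictly stable and strictly minimizing cone $C$, Sz\'ekelyhidi~\cite{Sz21} constructed area minimizing hypersurfaces with tangent cone $C\times\R$ at an isolated singular point. For smooth ambient metrics, Simon~\cite{Sim23} obtained every closed subset of $\R^k$ as a singular set (see also Liu~\cite{Liu26} and Halavati--Spolaor~\cite{HaS26}). In these examples the singular set may be very irregular, but it lies in a smooth submanifold. Rectifiability only provides submanifolds of class $C^1$. Our main result closes this gap for the class of cones studied in \cite{Sz21}.

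\begin{thm}\label{thm:T1}
Let $M$ be a codimension one stationary integral varifold in a smooth Riemannian manifold, and let $k\geq 1$. Let $\mathcal{S}$ be the set of points at which $M$ has a unique tangent cone, equal to $C\times\R^k$ with multiplicity one, where $C$ is a strictly stable and strictly minimizing cone with an isolated singularity. The cone $C$ may depend on the point. Then the following hold.
\begin{itemize}
\item[(i)] $\mathcal{S}$ is $C^\infty$-rectifiable, that is, $\mathcal{H}^k$-almost all of $\mathcal{S}$ is covered by countably many $C^\infty$ submanifolds of dimension $k$.
\item[(ii)] There is a set $\mathcal{E}\subset\mathcal{S}$ of Hausdorff dimension at most $k-1$ such that, for every $l$, the set $\mathcal{S}\setminus\mathcal{E}$ is covered by countably many $C^l$ submanifolds of dimension $k$.
\item[(iii)] For every $q\in\mathcal{S}\setminus\mathcal{E}$ and every $l$ there is a smooth $k$-dimensional submanifold $\Gamma$ through $q$ such that $\dist(z,\Gamma)=O(\dist(z,q)^l)$ for all singular points $z$ of $M$ near $q$.
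\end{itemize}
\end{thm}

Applying a diffeomorphism to the examples in \cite{Sim23} shows that, locally, any closed subset of any smooth $k$-dimensional submanifold can occur as $\mathcal{S}$. So for smooth metrics the regularity in (i) is optimal. Together with the result from \cite{Sim95} recalled above, we get the following.

\begin{cor}\label{cor:min}
Let $M$ be an area minimizing boundary in an open subset of $\R^{d+1}$, with $d\geq 8$. Suppose that the singular cones $C\subset\R^8$ for which $C\times\R^{d-7}$ is a tangent cone of $M$ are strictly stable and strictly minimizing. Then the singular set of $M$ is $C^\infty$-rectifiable of dimension $d-7$.
\end{cor}

The only known singular minimizing hypercones in $\R^8$ are the cones over $S^3\times S^3$ and $S^2\times S^4$, and both satisfy this hypothesis. For area minimizing hypersurfaces, $k=1$, and quadratic cones $C$, the uniqueness required in Theorem~\ref{thm:T1} holds at every point \cite{Sim94, Sz20, FTW25}.

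The closest earlier work is Simon's~\cite{Sim93}, where submanifolds of class $C^{1,\alpha}$ are obtained under an integrability assumption on the cross section. We are not aware of an earlier result that goes beyond $C^1$ without integrability. Theorem~\ref{thm:T1} has relatives for other problems. Franceschini--Zato\'n~\cite{FZ25}, building on Figalli--Ros-Oton--Serra~\cite{FRS20}, proved smoothness of the singular set in the obstacle problem outside of a set of codimension one, and Sun--Wang--Xue~\cite{SWX25} obtained $C^{2,\alpha}$ regularity for cylindrical singular sets of the mean curvature flow. Brena--De Lellis--Franceschini~\cite{BDF25} showed that a stationary integral varifold is itself $C^\infty$-rectifiable.

A natural approach to higher regularity is to expand $M$ around its tangent cone to higher and higher order. There are two obstacles to this. If $C$ is not integrable, then the convergence to the tangent cone may be only logarithmic, so the expansion cannot get started. In addition, over the gaps in the singular set we have no description of $M$ near the axis. We avoid expansions, and only estimate high order finite differences in the direction of the axis. We do so in a weighted norm which allows for growth towards the axis, and which is too weak to see the deformations of $C$. The gaps enter through a single function, the radius down to which $M$ still resembles the cylinder.

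This estimate uses neither stability nor minimality of the cone, and it holds in any codimension. When there are no gaps it gives our second result.

\begin{thm}\label{thm:T2}
Let $M$ be a stationary integral varifold of any codimension in a smooth Riemannian manifold, and let $\Gamma$ be an embedded topological $k$-manifold. Suppose that for each $q\in\Gamma$ there is a multiplicity one cylinder $\CC_q\cong C_q\times\R^k$ such that, in local coordinates,
\[ t_j^{-1}(M-q_j)\to\CC_q \quad\text{ whenever } q_j\in\Gamma,\ q_j\to q,\ t_j\to 0. \]
Here $C_q$ is any minimal cone of dimension at least three with an isolated singularity. Then $\Gamma$ is a $C^\infty$ submanifold, and it is relatively open in the singular set of $M$.
\end{thm}

The hypothesis is the kind of information given by $C^{1,\alpha}$ regularity theorems, such as Ye's~\cite{Ye26} for special Lagrangians. The analogous statement for triple junctions goes back to Kinderlehrer--Nirenberg--Spruck~\cite{KNS78}, see also Krummel~\cite{Kru14}. Mazzeo--Parker~\cite{MP26} suggested that for analytic metrics a sufficiently regular singular set should be analytic, and they report forthcoming work of Halavati and Spolaor on this question. Theorem~\ref{thm:T2} is a counterpart in the smooth category.

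Two problems are left open here. First, we do not know whether Corollary~\ref{cor:min} holds without the assumption on the cones. That assumption enters only through Lemma~\ref{lem:rigid}, whose conclusion fails for a strictly stable minimizing cone that is not strictly minimizing, if such a cone exists. Second, our method does not distinguish analytic metrics from smooth ones, so it does not address the conjecture in \cite{Sz21} on analyticity of the singular set in Euclidean space.

The paper is organized as follows. Section~\ref{sec:prelim} contains two Liouville theorems and a fact about polynomial approximation. In Section~\ref{sec:axis} we define the neck radius, prove the main estimate, Proposition~\ref{prop:main}, and deduce Theorem~\ref{thm:T2}. In Section~\ref{sec:structure} we show that where the neck radius vanishes to finite order, $\mathcal{S}$ is close to an algebraic hypersurface of the axis at most scales. This leads to Theorem~\ref{thm:T1}.

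\section{Preliminary results}\label{sec:prelim}

Our reference for varifolds is \cite{SimGMT}. Points of $\R^n\times\R^k$ are written $(x,y)$, we put $r=|x|$, and $B_s\subset\R^k$ is the closed ball of radius $s$ about $0$. By a \emph{regular cone} we mean a minimal cone $C\subset\R^n$ of dimension $m\geq3$, which is not a linear subspace, and whose link $\Sigma$ is a smooth closed embedded submanifold of the sphere. We write $\CC=C\times\R^k$, taken with multiplicity one, and $\CC^*=\CC\cap\{r>0\}$.

Let $W$ be an $\R^n$-valued function on a subset of $\CC^*$ which is a union of links $r\Sigma\times\{y\}$. We denote by $W^\top$ and $W^\perp$ its components tangent and normal to $C$, and by $\ol{W}(r,y)\in\R^n$ its average over $r\Sigma\times\{y\}$. We call $W$ \emph{balanced} if $W-\ol W$ is normal to $C$. This is a linear condition, preserved by dilations and by translations in $y$.

The symmetric map $Se=\ol{e^\perp}$ of $\R^n$ is positive definite. Indeed, if $e^\perp=0$ for some $e\neq0$, then $C$ is invariant under translation by $e$, so it is smooth at $0$ and hence a subspace. If $W$ is balanced, then $W^\top=\ol W^{\top}$ and $\ol{W^\perp}=S\ol W$. So $W$ is determined by its normal component:
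\begin{equation}\label{eq:balanced}
W=W^\perp+\big(S^{-1}\ol{W^\perp}\big)^\top .
\end{equation}

The Jacobi operator on normal vector fields along $\CC^*$ has the form
\[ L=\partial_r^2+\frac{m-1}{r}\partial_r+\frac{1}{r^2}L_\Sigma+\Delta_y, \]
where $L_\Sigma$ is a self-adjoint elliptic operator on $\Sigma$. Let $\phi_1,\phi_2,\ldots$ be an orthonormal basis of eigensections of $-L_\Sigma$. We write the eigenvalues, in increasing order, as $\sigma_j^2-(m-2)^2/4$, with $\sigma_j$ non-negative or imaginary. Then $r^{-(m-2)/2\pm\sigma_j}\phi_j$ are Jacobi fields. Given $C$, we fix an irrational number $\tau$ such that
\begin{equation}\label{eq:tau}
0<\tau<\frac{m-2}{2}+\operatorname{Re}\sigma_1,\qquad \tau\neq\frac{m-2}{2}-\operatorname{Re}\sigma_j\ \text{ for all } j .
\end{equation}
This is possible since $m\geq 3$. All constants below may depend on $C$, $k$ and $\tau$.

\begin{lemma}\label{lem:liouville}
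Suppose that $Lu=0$ on $\CC^*$, and $|u|\leq r^{-\tau}(1+r+|y|)^a$ for some $a\geq0$. Then $u$ is a polynomial in $y$. If $a=0$, then $u=0$.
\end{lemma}

\begin{proof}
The function $u_j(r,y)=r^{(m-2)/2}\int_\Sigma u(r\,\cdot\,,y)\cdot\phi_j$ satisfies
\begin{equation}\label{eq:bessel}
(r\partial_r)^2u_j+r^2\Delta_yu_j=\sigma_j^2u_j ,
\end{equation}
and by interior estimates $|u_j|+r|\partial_ru_j|\leq C_1r^{(m-2)/2-\tau}(1+r+|y|)^a$. Let $Z$ be one of the modified Bessel functions $I_{\sigma_j},K_{\sigma_j}$, and let $\psi\in C_c^\infty(\R^k\setminus\{0\})$. Then
\[ w(r,y)=\int e^{-iy\cdot\zeta}Z(r|\zeta|)\psi(\zeta)\,d\zeta \]
also solves \eqref{eq:bessel}, and it is a Schwartz function of $y$. Therefore
\[ \int_{\R^k} r\,(u_j\partial_rw-w\,\partial_ru_j)\,dy \]
is independent of $r$. For $Z=I_{\sigma_j}$, the Schwartz seminorms of $w$ and $r\partial_rw$ are $O(r^{\operatorname{Re}\sigma_j})$ as $r\to0$, so the integral vanishes by \eqref{eq:tau}. For $Z=K_{\sigma_j}$ they decay exponentially as $r\to\infty$, so it vanishes again.

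Thus for each $r$ the Fourier transform $\hat u_j$ in $y$ satisfies
\[ \hat u_j\,\partial_r[Z(r|\zeta|)]=Z(r|\zeta|)\,\partial_r\hat u_j \]
as distributions on $\R^k\setminus\{0\}$, for both choices of $Z$. The Wronskian of $I_{\sigma_j}$ and $K_{\sigma_j}$ has no zeros, so $\hat u_j$ is supported at $\zeta=0$. Hence each $u_j$ is a polynomial in $y$ of degree at most $a$, and the same follows for $u$.

If $a=0$, then $u_j$ is independent of $y$. It is then a combination of $r^{\pm\sigma_j}$, or of $1$ and $\ln r$ if $\sigma_j=0$. By \eqref{eq:tau} no non-zero such combination is bounded by a multiple of $r^{(m-2)/2-\tau}$ on all of $(0,\infty)$.
\end{proof}

Now suppose that $C$ is a strictly stable and strictly minimizing hypercone, in the sense of Hardt--Simon~\cite{HS85}. Strict stability means that $\sigma_1>0$. We put $\gamma=\frac{m-2}{2}-\sigma_1>0$, and for such cones we always choose $\tau>\gamma$ in \eqref{eq:tau}. By \cite[Theorems 2.1 and 3.2]{HS85}, the two components of $\R^n\setminus C$ are foliated by the dilations of smooth, connected, properly embedded minimal hypersurfaces $H_+$ and $H_-$. Near infinity these are graphs over $C$ of non-zero multiples of $r^{-\gamma}(\phi_1+o(1))$, where $\phi_1$ has no zeros. In particular $\dist(x,C)\geq c|x|^{-\gamma}$ on $H_\pm$, for some $c>0$. Define a continuous function $f$ on $\R^n$ by $f=\pm t^{1+\gamma}$ on $tH_\pm$ and $f=0$ on $C$. By scaling,
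\begin{equation}\label{eq:f}
|f(x)|\leq c^{-1}|x|^\gamma\dist(x,C).
\end{equation}

The next result is an elementary relative of the Liouville theorems of Simon~\cite{Sim21} and Edelen--Sz\'ekelyhidi~\cite{ES24}.

\begin{lemma}\label{lem:rigid}
Let $C$ be a strictly stable and strictly minimizing hypercone. Let $V$ be a codimension one stationary integral varifold in $\R^{n+k}$ whose density ratios are uniformly bounded. If $\dist(x,C)\leq K|x|^{-\tau}$ for all $(x,y)\in\spt V$, for some $K$, then $\spt V\subset\CC$.
\end{lemma}

\begin{proof}
By \eqref{eq:f}, on $\spt V$ we have
\begin{equation}\label{eq:fdecay}
|f|\leq c^{-1}\min\{r^{1+\gamma},Kr^{\gamma-\tau}\}.
\end{equation}
Suppose that $f_0=\sup_{\spt V}f>0$, and take a maximizing sequence $(x_j,y_j)$. Since $\tau>\gamma$, the $x_j$ are bounded. A subsequence of the translates $V-(0,y_j)$ converges to a stationary integral varifold $V'$, and by the monotonicity formula the supports converge locally in the Hausdorff sense. So $\spt V'$ satisfies \eqref{eq:fdecay}, lies in $\{f\leq f_0\}$, and touches the connected minimal hypersurface $\{f=f_0\}\times\R^k$. The strong maximum principle of Solomon--White~\cite{SW89} implies that $\spt V'$ contains this hypersurface, which contradicts \eqref{eq:fdecay} for large $r$. Thus $f\leq0$ on $\spt V$, and in the same way $f\geq0$.
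\end{proof}

Finally we recall how finite differences control polynomial approximation. Fix an integer $N$. For a continuous map $Z$ from $B_t$ to a Banach space, let $\Delta_hZ(y)=Z(y+h)-Z(y)$, and
\[ [Z]_t=\sup\big\{\Vert\Delta_h^{N+1}Z(y)\Vert \,:\, y,\ y+(N+1)h\in B_t\big\}. \]
Then there is a polynomial $P$ of degree at most $N$ such that
\begin{equation}\label{eq:whitney}
\sup_{B_t}\Vert Z-P\Vert\leq C_N[Z]_t ,
\end{equation}
where $C_N$ depends only on $N$ and $k$. For real valued $Z$ this is Whitney's inequality, in the form due to Brudnyi~\cite{Bru70}. Increasing $C_N$, we can take $P$ to be the Lagrange interpolant of $Z$ at a fixed unisolvent set of nodes, scaled to $B_t$. This choice is linear in $Z$, so the general case follows by composing with linear functionals.

\section{Regularity along the axis}\label{sec:axis}

In this section $C$ is any regular cone, of any codimension. We will show that if $M$ resembles $\CC$ down to distance $|y|^p$ from a possibly curved axis, then this axis is described by a polynomial up to errors of order $|y|^p$.

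The idea is the following. We parametrize $M$ by $(x+W(x,y),y)$, so that $LW^\perp$ is quadratic in the derivatives of $W$. These derivatives are small, but they need not decay as $r\to0$. In a norm with weight $r^{-\tau}$ the operator $L$ has good estimates by Lemma~\ref{lem:liouville}, but such a norm does not by itself control products. However, if we measure many derivatives in $y$, then we can interpolate between the weighted norm and the scale invariant smallness of $\nabla W$. This allows the quadratic terms to be absorbed.

\subsection{The neck radius}
Let $g$ be a smooth metric on an open subset of $\R^{n+k}$, and let $M$ be a $g$-stationary integral varifold of dimension $m+k$ and finite mass. We write $g_0$ for the Euclidean metric, and $M_{q,t}=t^{-1}(M-q)$. We view $M_{q,t}$ as an integral varifold in $\R^{n+k}$, and we fix a metric $\dd$ inducing the weak convergence of varifolds in $\R^{n+k}$.

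\begin{definition}\label{defn:point}
We say that $q$ is a \emph{$\delta$-point} if $M$ is $g$-stationary in the ball of radius $\delta^{-1}$ about $q$, on this ball $|\partial^j(g-g_0)|\leq\delta$ for $0\leq j\leq\delta^{-1}$, and
\[ \dd(M_{q,t},\CC)\leq\delta\quad\text{ for all } 0<t\leq1. \]
\end{definition}

We write $\Psi(\epsilon)$ for quantities that are independent of $M,g$ and tend to zero with $\epsilon$. Suppose that $0$ is an $\epsilon$-point, and that $\dd(M_{q,t},\CC)\leq\epsilon$ for some $|q|\leq4$ and $t\leq1$. Then in any fixed ball the support of $M_{q,t}$ is within $\Psi(\epsilon)$ of $\CC$, by the monotonicity formula. By Allard's theorem~\cite{All72}, outside of any fixed neighborhood of the axis it is a multiplicity one graph over $\CC$ in this ball, with $C^5$-norm at most $\Psi(\epsilon)$.

For the rest of this subsection, $\epsilon$ is small and $0$ is an $\epsilon$-point.

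\begin{definition}\label{defn:chain}
A \emph{chain} of length $J\geq 0$ over $y\in B_1$ is a sequence $x_0,\ldots,x_J\in\R^n$ such that $|x_0|\leq1$, $|x_i-x_{i-1}|\leq2^{-i}$, and
\[ \dd(M_{(x_i,y),2^{-i}},\CC)\leq\epsilon\quad\text{ for } 0\leq i\leq J. \]
The \emph{neck radius} $\lambda(y)$ is the infimum of $2^{-J}$ over all chains over $y$, or $\infty$ if there are none. We set $\Lambda(s)=\sup_{B_s}\lambda$ for $0<s\leq1$. For any other $\epsilon$-point $q$ we define $\Lambda_q$ by first translating $q$ to the origin.
\end{definition}

\begin{lemma}\label{lem:chains}
\begin{itemize}
\item[(a)] Every chain satisfies $|x_i-x_{i-1}|\leq\Psi(\epsilon)2^{-i}$. Two chains over $y,y'$ with $|y-y'|\leq4\cdot2^{-i}$ satisfy $|x_i-x_i'|\leq\Psi(\epsilon)2^{-i}$. In particular $|x_i|\leq\Psi(\epsilon)$.
\item[(b)] If $(x,y)$ is an $\epsilon$-point with $|(x,y)|\leq1$, then $\lambda(y)=0$ and $|x|\leq|y|$.
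\item[(c)] Given $\epsilon$ and $\eta\in(0,1]$, there is a $\delta\in(0,\epsilon)$ such that if $0$ is a $\delta$-point, then $\Lambda(s)\leq\eta s$ for all $s\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $M_{q,t}$ and $M_{q',t'}$ are both within $\epsilon$ of $\CC$, where $t'\in\{t,t/2\}$ and $|q-q'|\leq8t$. Then the $x$-components of $q,q'$ differ by at most $\Psi(\epsilon)t$. This follows by compactness, since no non-zero translation in $x$ preserves $\CC$. It gives the first claim in (a) directly. The second claim follows by induction on $i$, because the bound at step $i-1$ implies $|x_i-x_i'|\leq4\cdot2^{-i}$. The last one follows by comparing $x_0$ with the zero chain over $0$.

In (b), the constant sequence $x$ gives chains of every length over $y$, and we compare them with the zero chain using (a). For (c), if $|y|\leq s$ and $\eta s/2\leq t\leq1$, then $M_{(0,y),t}$ is a translate of $M_{0,t}$ along the axis by at most $2/\eta$. For small $\delta$ it is within $\epsilon$ of $\CC$, so we can take all $x_i=0$.
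\end{proof}

Next we parametrize $M$ outside of the neck radius. Let
\[ \mathcal{B}=\{(x,z)\in\CC \,:\, 1/2\leq|x|\leq2,\ |z|\leq1\}, \]
and for a function $W$ on part of $\CC^*$ write
\[ W_{r,y}(x,z)=r^{-1}W(rx,y+rz). \]

\begin{prop}\label{prop:param}
There is a smooth balanced function $W$ on an open subset of $\CC^*$, such that $W_{r,y}$ is defined on $\mathcal{B}$ whenever $y\in B_1$, $0<r\leq1$ and $r\geq\lambda(y)$. It has the following properties.
\begin{itemize}
\item[(i)] The map $(x,y)\mapsto(x+W(x,y),y)$ is an immersion into the regular part of $M$.
\item[(ii)] If $x_i$ belongs to a chain over $y$ and $2^{-i-1}<r\leq2^{-i}$, then
\[ \Vert W_{r,y}-r^{-1}x_i\Vert_{C^3(\mathcal{B})}\leq\Psi(\epsilon). \]
If $(x,y)$ is a $\delta$-point with $|(x,y)|\leq1$ and $\delta\leq\epsilon$, then for all $r\leq1$ we have $\Vert W_{r,y}-r^{-1}x\Vert_{C^3(\mathcal{B})}\leq\Psi(\delta)$.
\item[(iii)] Let $x_0,\ldots,x_J$ be a chain over $y$, and let $(x,y)\in\spt M$ with $|x|\leq1/2$. Then either $|x-x_J|\leq2^{-J}$, or $x=x'+W(x',y)$ for some $x'\in C$ with $2^{-J-1}\leq|x'|\leq1$.
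\end{itemize}
\end{prop}

\begin{proof}
Fix an element $x_i$ of a chain over $y$. Translate and rescale so that $(x_i,y)=0$ and $2^{-i}=1$, and consider pairs $(r',y')$ with $1/4<r'<4$ and $|y'|<2$. There are small constants $c_0<c_1$, depending on $C$, with the following property for small $\epsilon$. For $\xi\in\R^n$ with $|\xi|\leq c_0$ and for $x'\in r'\Sigma$, there is exactly one vector $v_\xi(x',y')$, normal to $C$ at $x'$ and of length at most $c_1$, such that
\[ (x'+\xi+v_\xi(x',y'),y')\in\spt M. \]
As a function of $(\xi,x',y')$ it is smooth, and $\Psi(\epsilon)$-close in $C^4$ to the corresponding function for $M=\CC$, which is $-\xi^\perp+O(|\xi|^2)$. The average of the latter is $-S\xi+O(|\xi|^2)$. By the implicit function theorem, if $c_0$ is small, the equation $\ol{v_\xi}(r',y')=0$ has exactly one solution $\xi=\xi(r',y')$ with $|\xi|\leq c_0$. Then $W=\xi+v_\xi$ is smooth and balanced, satisfies (i), and has $C^3$-norm at most $\Psi(\epsilon)$.

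Now undo the normalization. If the domains of two of these local functions overlap, then their scales are comparable, and by Lemma~\ref{lem:chains}(a) their centers $x_i,x'_{i'}$ differ by at most $\Psi(\epsilon)2^{-i}$. By the uniqueness of $\xi$ and $v_\xi$, the two functions agree on the overlap. This defines $W$ and proves the first part of (ii). The second part follows from the same local construction, applied to the constant chain with $\delta$ in place of $\epsilon$.

For (iii), suppose that $|x-x_J|>2^{-J}$, and let $i$ be the first index with $|x-x_i|>2^{-i}$. Then $i\geq1$ and $|x-x_i|\leq3\cdot2^{-i}$. In this range the $y$-slice of $M$ is a graph over $x_i+C$. The map $x'\mapsto x'+W(x',y)$ is $C^1$-close to translation by $x_i$ on a larger annulus, so its image contains $x$.
\end{proof}

From (ii) we see that for $y\in B_1$ and $\lambda(y)\leq r\leq1$, with $r>0$,
\begin{equation}\label{eq:small}
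|\ol W(r,y)|+|\nabla\ol W(r,y)|+\Vert W_{r,y}-r^{-1}\ol W(r,y)\Vert_{C^3(\mathcal{B})}\leq\Psi(\epsilon).
\end{equation}

\subsection{The main estimate}
Given an integer $N$, let
\[ a=N+\tfrac12,\qquad b=1+\tau,\qquad p=a/b . \]
We call $p$ an \emph{admissible exponent} if it has this form and $p>1$. Admissible exponents are irrational, and they can be arbitrarily large. Fix $\alpha\in(0,1)$. For $\Lambda(t)\leq r\leq1$ we regard $y\mapsto W_{r,y}$ as a map from $B_t$ to $C^{2,\alpha}(\mathcal{B})$, and we put
\[ \omega(r,t)=[\,y\mapsto W_{r,y}\,]_t . \]

\begin{prop}\label{prop:main}
Let $p$ be admissible, and let $\epsilon$ be sufficiently small, depending on $p$. Suppose that $0$ is an $\epsilon$-point, and that for some $A\geq1$ and $s\in(0,1]$ we have
\[ \Lambda(t)\leq At^p\quad\text{ for all } t\in[s,1]. \]
Then
\[ \omega(r,s)\leq\left(\frac{As^p}{r}\right)^{b}\quad\text{ for } As^p\leq r\leq s. \]
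\end{prop}

\begin{proof}
We use a blowup argument, in the spirit of Simon's proof of the Schauder estimates~\cite{Sim97}. Define
\[ \mathcal{D}=\{(r,t) \,:\, s\leq t\leq1,\ At^p\leq r\leq t\},\qquad \mathcal{N}=\sup_{\mathcal{D}}\left(\frac{r}{At^p}\right)^b\omega(r,t). \]
We can assume that $\mathcal D$ is not empty. Since $r\geq s^p$ on $\mathcal{D}$, \eqref{eq:small} shows that $\mathcal{N}<\infty$. It is enough to prove that $\mathcal{N}\leq1$, so suppose that $\mathcal{N}>1$ for a sequence of examples with $\epsilon\to0$.

Choose $(r_0,t_0)\in\mathcal{D}$ and $y_0,h_0$, with $y_0$ and $y_0+(N+1)h_0$ in $B_{t_0}$, such that
\begin{equation}\label{eq:max}
\Vert\Delta_{h_0}^{N+1}W_{r_0,y_0}\Vert_{C^{2,\alpha}(\mathcal{B})}\geq\frac D2,\qquad\text{ where } D=\mathcal{N}\left(\frac{At_0^p}{r_0}\right)^b .
\end{equation}
Here and below the differences act on the parameter $y$. We suppress the index of the sequence, and the constants $C_1,C_2,\ldots$ are independent of it. Let $\mu\to0$ be such that $\mu^2\geq\epsilon$, and $\mu$ is at least a large fixed multiple of the bound $\Psi(\epsilon)$ in \eqref{eq:small}.

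\medskip
\noindent{\em Step 1.} We show that $D\to0$. By \eqref{eq:small} and \eqref{eq:max},
\[ D/2\leq r_0^{-1}|\Delta_{h_0}^{N+1}\ol W(r_0,y_0)|+C_1\mu . \]
Fix $R>1$ with $R^{-\tau}\leq1/4$. If $Rr_0>t_0$, then the first term on the right is at most $C_1R\mu$, because $\ol W(r_0,\cdot)$ is $\mu$-Lipschitz on $B_{t_0}$. If $Rr_0\leq t_0$, then $(Rr_0,t_0)\in\mathcal{D}$, and so
\[ |\Delta_{h_0}^{N+1}\ol W(Rr_0,y_0)|\leq Rr_0\,\omega(Rr_0,t_0)\leq R^{-\tau}r_0D. \]
Since $|\partial_r\ol W|\leq\mu$, the first term is now at most $D/4+C_1R\mu$. In both cases $D\leq C_2\mu$. As $\mathcal{N}>1$, $A\geq1$ and $r_0\leq t_0$, it follows that
\begin{equation}\label{eq:interior}
At_0^p/r_0\to0\quad\text{ and }\quad t_0\to0 .
\end{equation}

\medskip
\noindent{\em Step 2.} We show that for all $(r,t)\in\mathcal{D}$, using the norm of $C^{0,\alpha}(\mathcal{B})$,
\begin{equation}\label{eq:tame}
[\,y\mapsto LW_{r,y}^\perp\,]_t\leq C_3\,\mu\,\mathcal{N}\left(\frac{At^p}{r}\right)^b .
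\end{equation}
Fix $r$, and consider
\[ F(y)=(rW_{r,y},\nabla W_{r,y},\nabla^2W_{r,y}). \]
This takes values in a Banach space $X$ of $C^{0,\alpha}$ sections over $\mathcal{B}$. We have $\Vert F\Vert\leq\mu$ and $[F]_{t'}\leq C_4\,\omega(r,t')$, with $C_4\geq1$.

The immersion $(x,z)\mapsto(x+W_{r,y},z)$ of $\mathcal{B}$ is minimal for the rescaled metric. Along the immersion, the coefficients of this metric and their first derivatives are the values of $g$ and $r\partial g$ at $(rx+rW_{r,y},y+rz)$. So the mean curvature vector is a smooth function of $(x,z)$, $y$, and the value of $F(y)$. For $g=g_0$ this function depends only on $(x,z)$ and on the last two entries of $F$. It vanishes at $F=0$, and its linearization there is $LW^\perp_{r,y}$, because $\CC$ is minimal. Taking the component normal to $\CC$, we obtain an equation
\[ LW_{r,y}^\perp=Q_0(F(y))+Q_1(y,F(y)). \]
Here $Q_0$ is a fixed smooth map from a ball about $0$ in $X$ to $C^{0,\alpha}(\mathcal{B})$, which vanishes together with its derivative at $0$. The map $Q_1$ accounts for $g-g_0$. By Definition~\ref{defn:point} its $C^{N+1}$-norm is at most $C_5\epsilon\leq C_5\mu^2$, uniformly for $r\leq1$ and $y\in B_1$. Therefore, for any fixed $R_1$ and small $\mu$, the map
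\[ G(y,\zeta)=\mu^{-2}\big(Q_0(C_4\mu\zeta)+Q_1(y,C_4\mu\zeta)\big) \]
is uniformly bounded in $C^{N+1}$ on $B_1\times\{\Vert\zeta\Vert\leq R_1\}$. With $Z=F/(C_4\mu)$ we have $LW_{r,y}^\perp=\mu^2G(y,Z(y))$.

Define $\rho$ by $\mathcal{N}(A\rho^p/r)^b=\mu$. Then $A\rho^p\leq r$ and $\rho\leq1$, and the right side of \eqref{eq:tame} equals $C_3\mu^2(t/\rho)^a$. If $t\geq\rho$, then \eqref{eq:tame} holds simply because $G$ is bounded. If $t<\rho$, then $(r,t')\in\mathcal{D}$ for all $t'\in[t,\rho]$, so that $[Z]_{t'}\leq(t'/\rho)^a$. In this case \eqref{eq:tame} follows from Lemma~\ref{lem:comp} below.

\medskip
\noindent{\em Step 3.} We take the limit of the balanced functions
\[ v=D^{-1}\Delta_{h_0}^{N+1}W_{r_0,y_0}. \]
Let $\kappa=r_0/t_0\leq1$. For $(x,z)\in\CC^*$ put $r=r_0|x|$ and $t=t_0+r_0(|x|+|z|)$. By \eqref{eq:interior}, for $(x,z)$ in any compact subset of $\CC^*$ we eventually have $(r,t)\in\mathcal{D}$. So $v$ is defined there, and the definition of $\mathcal{N}$ gives
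\begin{equation}\label{eq:vbound}
|v(x,z)|\leq|x|^{-\tau}\big(1+\kappa(|x|+|z|)\big)^a ,
\end{equation}
together with local $C^{2,\alpha}$ bounds. By \eqref{eq:tame}, $Lv^\perp\to0$ in $C^{0,\alpha}_{loc}$.

Along a subsequence, $\kappa\to\kappa_\infty$ and $v\to v_\infty$ in $C^2_{loc}$, with $Lv_\infty^\perp=0$. The Schauder estimates applied to $v^\perp-v_\infty^\perp$, together with \eqref{eq:balanced}, show that the convergence holds in $C^{2,\alpha}_{loc}$. Hence $v_\infty\neq0$ by \eqref{eq:max}. If $\kappa_\infty=0$, this contradicts \eqref{eq:vbound}, Lemma~\ref{lem:liouville} and \eqref{eq:balanced}.

Suppose then that $\kappa_\infty>0$. By Lemma~\ref{lem:liouville} and \eqref{eq:balanced}, $v_\infty$ is a polynomial in $z$. Since $|h_0|\leq 2t_0$, we can assume that $h_0/r_0\to h$. For an integer $l\geq1$, the difference $\Delta_{lh_0}$ is the sum of the translates of $\Delta_{h_0}$ by $0,h_0,\ldots,(l-1)h_0$. Therefore $D^{-1}\Delta_{lh_0}^{N+1}W_{r_0,y_0}(x,z)$ converges to
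\[ \Pi(l)=\sum_{i_0,\ldots,i_N=0}^{l-1}v_\infty\big(x,z+(i_0+\cdots+i_N)h\big). \]
Using the definition of $\mathcal{N}$ as above, with $t$ increased by $2lt_0$, we find that $\Pi(l)=O(l^a)$ as $l\to\infty$, for fixed $(x,z)$. On the other hand each power sum $\sum_{i=0}^{l-1}i^j$ is a polynomial in $l$ without constant term, so $\Pi$ is a polynomial divisible by $l^{N+1}$. Since $a<N+1$, it vanishes identically. Then $v_\infty(x,z)=\Pi(1)=0$, which is again a contradiction.
\end{proof}

It remains to supply the composition estimate used in Step 2. It is a pointwise version of the usual tame estimates of Moser type.

\begin{lemma}\label{lem:comp}
There are constants $R_1,C_1\geq 1$, depending only on $N$ and $k$, with the following property. Let $0<t\leq\rho\leq1$, and let $Z:B_\rho\to X$ be a continuous map to a Banach space with $\Vert Z\Vert\leq1$ and
\[ [Z]_{t'}\leq(t'/\rho)^a\quad\text{ for all } t'\in[t,\rho]. \]
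Then for any Banach space valued $C^{N+1}$ map $G$ on $B_1\times\{\zeta\in X:\Vert\zeta\Vert\leq R_1\}$,
\[ [\,y\mapsto G(y,Z(y))\,]_t\leq C_1\Vert G\Vert_{C^{N+1}}(t/\rho)^a . \]
\end{lemma}

\begin{proof}
Replacing $y$ by $\rho y$ does not increase the norm of $G$, so we can assume that $\rho=1$, and also that $\Vert G\Vert_{C^{N+1}}=1$. Let $t_i=\min\{2^it,1\}$, up to the first index for which $t_i=1$. By \eqref{eq:whitney} there are polynomials $P_i$ of degree at most $N$ with $\Vert Z-P_i\Vert\leq C_Nt_i^a$ on $B_{t_i}$. Then $P_{i+1}-P_i$ is $O(t_i^a)$ on $B_{t_i}$, and hence it is $O(t_i^{a-N})=O(t_i^{1/2})$ on $B_1$. The last polynomial is bounded on $B_1$. Summing, we get $\Vert P_0\Vert\leq R_1$ on $B_1$ for a suitable $R_1$.

It follows that $G(y,P_0(y))$ is bounded in $C^{N+1}(B_1)$, so its differences of order $N+1$ in $B_t$ are $O(t^{N+1})$. On $B_t$ it differs from $G(y,Z(y))$ by $O(t^a)$. Since $a<N+1$, this gives the result.
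\end{proof}

\subsection{Proof of Theorem~\ref{thm:T2}}
We now apply the main estimate at the smallest radius that it allows.

\begin{prop}\label{prop:expand}
Let $p$ and $\epsilon$ be as in Proposition~\ref{prop:main}, and let $A\geq1$. Suppose that $0$ is an $\epsilon$-point and $\Lambda(t)\leq At^p$ for all $t\leq1$. Then there is a polynomial $P:\R^k\to\R^n$ of degree less than $p$, with coefficients bounded by $K$, such that every chain over any $y\in B_1$ satisfies
\begin{equation}\label{eq:expand}
|x_i-P(y)|\leq K(|y|^p+2^{-i}).
\end{equation}
In addition $P(0)=0$, and every singular point $(x,y)$ of $M$ with $|x|\leq1/2$ and $|y|\leq1$ satisfies $|x-P(y)|\leq K|y|^p$. The constant $K$ depends on $p$ and $A$, but not on $M$.
\end{prop}

\begin{proof}
We allow $K$ to increase from line to line. Let $t_j=2^{-j}A^{-1/(p-1)}$ and $r_j=At_j^p\leq t_j$. Proposition~\ref{prop:main} gives $\omega(r_j,t_j)\leq1$, and so $[\ol W(r_j,\cdot)]_{t_j}\leq r_j$. By \eqref{eq:whitney} there are polynomials $P_j$ of degree at most $N$ with
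\[ |\ol W(r_j,\cdot)-P_j|\leq Kt_j^p\quad\text{ on } B_{t_j}. \]
By \eqref{eq:small}, $P_0$ is bounded, and $|P_{j+1}-P_j|\leq Kt_j^p$ on $B_{t_{j+1}}$. So for each multi-index $\nu$,
\[ |\partial^\nu(P_{j+1}-P_j)(0)|\leq Kt_j^{p-|\nu|}. \]
Recall that $p$ is not an integer. The coefficients of $P_j$ of order $|\nu|<p$ therefore converge, with error $O(t_j^{p-|\nu|})$, to those of a polynomial $P$. The coefficients of order $|\nu|>p$ are $O(t_j^{p-|\nu|})$. Thus $|\ol W(r_j,\cdot)-P|\leq Kt_j^p$ on $B_{t_j}$.

If $x_i$ belongs to a chain over $y\in B_{t_j}$, then $|x_i-\ol W(2^{-i},y)|\leq2^{-i}$, and $|\partial_r\ol W(\cdot,y)|\leq1$ between $2^{-i}$ and $r_j$. Hence $|x_i-P(y)|\leq K(t_j^p+2^{-i})$. Taking $j$ as large as possible, or letting $j\to\infty$ if $y=0$, gives \eqref{eq:expand} for $|y|\leq t_0$. For $|y|>t_0$ it holds because $x_i$ and $P$ are bounded.

The zero chain shows that $P(0)=0$. If $(x,y)$ is singular, then by Proposition~\ref{prop:param} we have $|x-x_J|\leq2^{-J}$ for every chain over $y$. The last claim follows, since $\lambda(y)\leq A|y|^p$.
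\end{proof}

\begin{cor}\label{cor:graph}
Let $p,\epsilon,A$ be as above. Let $E$ be a set of $\epsilon$-points with diameter at most $1/4$, such that $\Lambda_q(t)\leq At^p$ for all $q\in E$ and $t\leq1$. Then $E$ is contained in the graph $\{x=\xi(y)\}$ of a function $\xi$ of class $C^{\lfloor p\rfloor}$.
\end{cor}

\begin{proof}
For $q=(x_q,y_q)\in E$, let $P_q$ be the polynomial from Proposition~\ref{prop:expand}, written in the original coordinates, so that $P_q(y_q)=x_q$. Let $q'\neq q$ be another point of $E$, and $d=|y_q-y_{q'}|$. By Lemma~\ref{lem:chains}(b) we have $d>0$.

If $|y-y_q|\leq d$, then with respect to the base point $q$ there is a chain over $y$ with $2^{-J}\leq Ad^p$. It satisfies $|x_0-x_q|\leq\Psi(\epsilon)$, so it is also a chain with respect to $q'$. Applying \eqref{eq:expand} at both base points gives $|P_q(y)-P_{q'}(y)|\leq K'd^p$, and therefore
\[ |\partial^\nu(P_q-P_{q'})(y_q)|\leq K''d^{p-|\nu|}\quad\text{ for } |\nu|<p, \]
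with $K', K''$ independent of $q,q'$. The result follows from Whitney's extension theorem~\cite{Whi34}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T2}]
Let $q_0\in\Gamma$. Choose coordinates centered at $q_0$ in which $g(0)=g_0$ and $\CC_{q_0}=\CC$. Let $p$ be admissible, let $\epsilon$ be as in Proposition~\ref{prop:main}, and let $\delta$ be given by Lemma~\ref{lem:chains}(c) with $\eta=1$. By hypothesis, after a dilation there is an open neighborhood $\Gamma'$ of $0$ in $\Gamma$, with diameter at most $1/4$, which consists of $\delta$-points.

By Lemma~\ref{lem:chains}(b) the projection of $\Gamma'$ to $\R^k$ is injective. By invariance of domain its image contains a ball $B_{2\rho}$. For $q\in\Gamma'$ lying over $B_\rho$ we then have $\Lambda_q(t)=0$ for $t\leq\rho$, and $\Lambda_q(t)\leq t$ for all $t\leq1$. So Corollary~\ref{cor:graph} applies with $A=\rho^{1-p}$, and $\Gamma'$ is a $C^{\lfloor p\rfloor}$ graph over $B_\rho$. Since $q_0$ and $p$ are arbitrary, $\Gamma$ is smooth. Proposition~\ref{prop:param}(iii), applied to the constant chains, shows that there are no other singular points near $q_0$.
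\end{proof}

\section{The structure of the singular set}\label{sec:structure}

In this section $C$ is a strictly stable and strictly minimizing hypercone, and $\tau>\gamma$. In view of Corollary~\ref{cor:graph}, to prove Theorem~\ref{thm:T1} we need to show that at most points the neck radius vanishes to high order.

It is helpful to keep in mind the examples of \cite{Sz21, Sim23}. There the $y$-slice of $M$ is close to a leaf $\{f=\varphi(y)\}$ of the Hardt--Simon foliation, for a smooth function $\varphi$. The neck radius is comparable to $|\varphi|^{1/(1+\gamma)}$, and the singular set is $\{\varphi=0\}$. Near a zero of finite order, this set is close to the zero set of a polynomial. Our argument obtains the same conclusion without any such description of the slices.

\subsection{Scales of finite order}

\begin{prop}\label{prop:algebraic}
Let $p$ be admissible, with corresponding integer $N$, and let $\epsilon$ be sufficiently small, depending on $p$. Given $K\geq1$ and $\eta>0$, there is a $\delta\in(0,\epsilon)$ with the following property. Suppose that $0$ is a $\delta$-point, and that $s\in(0,1]$ satisfies
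\begin{equation}\label{eq:doubling}
\Lambda(s)\geq s^p,\qquad \Lambda(t)\leq K(t/s)^p\Lambda(s)\ \text{ for all } t\in[s,1].
\end{equation}
Then there is a non-zero polynomial $P$ on $\R^k$, of degree at most $N$, such that $\dist(y,P^{-1}(0))\leq\eta s$ for every $\delta$-point $(x,y)$ with $|(x,y)|\leq s$.
\end{prop}

\begin{proof}
Suppose that this fails for a sequence $M_j,g_j,s_j$ with $\delta_j\to0$, where $\epsilon,K,\eta$ are fixed. We omit the index $j$ from $W$ and $\Lambda$, and we write $\lambda_j=\Lambda(s_j)>0$. By Lemma~\ref{lem:chains}(c) we have $\lambda_j/s_j\to0$, and then \eqref{eq:doubling} implies $s_j\to0$. The constants $K_1,K_2,\ldots$ are independent of $j$.

\medskip
\noindent{\em Step 1.} We first show that $M_j$ approaches a translate of $\CC$ rapidly as we move away from the neck. Let $Y_j\subset B_{s_j}$ be the projection of the set of $\delta_j$-points with $|(x,y)|\leq s_j$. Along a subsequence, the closures of $s_j^{-1}Y_j$ converge in the Hausdorff distance to a compact set $Y$. By our assumption, no non-zero polynomial of degree at most $N$ vanishes on $Y$. So for large $j$,
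\begin{equation}\label{eq:norming}
\sup_{B_{2s_j}}\Vert P\Vert\leq K_1\sup_{Y_j}\Vert P\Vert
\end{equation}
for all real polynomials of degree at most $N$. Composing with linear functionals, the same holds for polynomials with values in a Banach space.

Apply Proposition~\ref{prop:main} at scale $2s_j$, with $A=K\lambda_js_j^{-p}\geq1$. Let $R_0=2^pK$. For any fixed $R\geq R_0$ and large $j$, we get
\[ \omega(R\lambda_j,2s_j)\leq(R_0/R)^b . \]
Put $r=R\lambda_j$, and $U(y)=W_{r,y}-r^{-1}\ol W(r,y)\in C^{2,\alpha}(\mathcal{B})$. Then $[U]_{2s_j}\leq2(R_0/R)^b$, so by \eqref{eq:whitney}, $U$ is within $2C_N(R_0/R)^b$ of a polynomial on $B_{2s_j}$. On $Y_j$ we have $\Vert U\Vert\leq\Psi(\delta_j)$, by Proposition~\ref{prop:param}(ii). Using \eqref{eq:norming} we conclude that
\begin{equation}\label{eq:fast}
\sup_{B_{2s_j}}\Vert U\Vert\leq K_2R^{-b}+K_1\Psi(\delta_j),
\end{equation}
where $K_2$ is independent of $R$.

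\medskip
\noindent{\em Step 2.} We blow up where the neck radius is largest. Since the positive values of $\lambda$ are powers of two, there is a $y_j\in B_{s_j}$ with $\lambda(y_j)=\lambda_j$. Let $x_j^*$ be the last element of a longest chain over $y_j$, and $q_j=(x_j^*,y_j)$. By the monotonicity formula, a subsequence of $(M_j)_{q_j,\lambda_j}$ converges to a stationary integral varifold $V$ in $\R^{n+k}$ with uniformly bounded density ratios. By Definition~\ref{defn:chain} we have $\dd(V,\CC)\leq\epsilon$.

The functions
\[ W_j'(x,y)=\lambda_j^{-1}\big(W(\lambda_jx,y_j+\lambda_jy)-x_j^*\big) \]
are defined on sets exhausting $\CC\cap\{r\geq R_0\}$. By Proposition~\ref{prop:param}(ii) and \eqref{eq:small}, they satisfy $|W_j'|\leq\Psi(\epsilon)(r+|y|)$ and have locally bounded $C^3$-norms. So along a subsequence they converge in $C^1_{loc}$ to a function $W_\infty$. By \eqref{eq:fast},
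\[ |W_\infty-\ol W_\infty|+r|\nabla W_\infty|\leq K_3r^{-\tau}\quad\text{ for all } r\geq R_0,\ y\in\R^k. \]
Integrating in $r$, we see that $\ol W_\infty(r,y)$ has a limit $\xi$ as $r\to\infty$. It is independent of $y$, because $\nabla_y\ol W_\infty\to0$ uniformly. Thus
\begin{equation}\label{eq:Winfty}
|W_\infty-\xi|\leq K_4r^{-\tau}.
\end{equation}

Fix a power of two $R'\geq2R_0$, and apply Proposition~\ref{prop:param}(iii) to chains that stop at scale $R'\lambda_j$. Every point of $\spt V$ is a limit of points in the supports of $(M_j)_{q_j,\lambda_j}$. So each $(x,y)\in\spt V$ satisfies either $|x-\ol W_\infty(R',y)|\leq2R'$, or $x=x'+W_\infty(x',y)$ for some $x'\in C$ with $|x'|\geq R_0$. In both cases \eqref{eq:Winfty} gives
\[ \dist(x-\xi,C)\leq K_5|x-\xi|^{-\tau}. \]
Lemma~\ref{lem:rigid} now shows that $\spt V\subset\CC+(\xi,0)$.

\medskip
\noindent{\em Step 3.} We extend the chain. The link of $C$ is a closed minimal hypersurface of a sphere, so it is connected. By the constancy theorem, $V$ is then a multiple of $\CC+(\xi,0)$. Since $\dd(V,\CC)\leq\epsilon$ and $\epsilon$ is small, the multiplicity is one and $|\xi|\leq1/2$. It follows that
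\[ (M_j)_{(x_j^*+\lambda_j\xi,\,y_j),\,\lambda_j/2}\to\CC . \]
For large $j$ we can therefore append $x_j^*+\lambda_j\xi$ to the chain over $y_j$. This gives $\lambda(y_j)\leq\lambda_j/2$, contradicting the choice of $y_j$.
\end{proof}

\subsection{The exceptional set}
If the neck radius vanishes only to finite order, then for a large exponent $p$ most scales satisfy \eqref{eq:doubling}. The counting argument for this is a form of Pliss's lemma~\cite{Pli72}, and it leads to the following dimension bound.

\begin{prop}\label{prop:dim}
Let $p_0$ be admissible and $\theta\in(0,1)$. There are $0<\delta<\epsilon$, with $\epsilon$ as small as Proposition~\ref{prop:main} requires for $p_0$, such that the following holds. If $E$ is a set of $\delta$-points with diameter at most $1/4$, then
\[ E'=\Big\{q\in E \,:\, \sup_{0<t\leq1}t^{-p_0}\Lambda_q(t)=\infty\Big\} \]
has Hausdorff dimension at most $k-1+2\theta$.
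\end{prop}

\begin{proof}
Choose an admissible $p\geq p_0/\theta$, with corresponding integer $N$, and choose $\epsilon$ small enough for both $p_0$ and $p$. By Wongkew~\cite{Won93}, the $t$-neighborhood of the zero set of a non-zero polynomial of degree at most $N$ meets a unit cube in a set of volume $O(t)$, with a constant depending only on $N,k$. So there is a $C_1=C_1(N,k)$ with the following property. If a cube of side $\rho$ is divided into $\beta^k$ equal subcubes, then at most $C_1\beta^{k-1}$ of them come within $\rho/\beta$ of such a zero set. Fix an integer $\beta\geq2$ with $C_1\leq\beta^\theta$. Let $\delta$ be given by Proposition~\ref{prop:algebraic} for $K=\beta^p$ and $\eta=(2\sqrt k\,\beta)^{-1}$. Decreasing $\delta$, we also have $\Lambda_q(t)\leq t$ for all $q\in E$.

Let $Y$ be the projection of $E$ to $\R^k$. By Lemma~\ref{lem:chains}(b), this projection shrinks distances in $E$ by a factor of at most $2$. Put $s_i=\beta^{-i}$, and consider nested grids of half-open cubes in $\R^k$, where the cubes of generation $i\geq1$ have side $s_i/(2\sqrt k)$. Call a cube \emph{thin} if at most $\beta^{k-1+\theta}$ of its $\beta^k$ children meet $Y$.

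Let $q=(x,y)\in E'$. Then $\Lambda_q(t)>0$ for all $t$, so we can define
\[ c_i=\log_\beta\big(s_i^{-p}\Lambda_q(s_i)\big). \]
We have $c_0\leq0$, and $c_{i+1}\leq c_i+p$ because $\Lambda_q$ is monotone. Call $i\geq1$ a \emph{record} if $c_i\geq\max\{0,c_1,\ldots,c_{i-1}\}$. At a record, \eqref{eq:doubling} holds for $\Lambda_q$ with $s=s_i$ and $K=\beta^p$. The points of $E$ over the cube of generation $i$ containing $y$ are within $s_i$ of $q$. By Proposition~\ref{prop:algebraic}, this cube is therefore thin.

The quantity $\max\{0,c_1,\ldots,c_i\}$ increases only at records, and by at most $p$ each time. So there are at least $c_J/p$ records among $1,\ldots,J$. Since $q\in E'$, there are infinitely many $J$ with $\Lambda_q(s_J)\geq s_J^{p_0}$, that is, with $c_J\geq(p-p_0)J$. For each such $J$, all but at most $\theta J$ of the cubes of generations $1,\ldots,J$ containing $y$ are thin.

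Now give weight $1$ to each of the finitely many cubes of generation $1$ that meet $Y$, and divide the weight of every cube equally among those of its children that meet $Y$. The total weight of any disjoint family of cubes is then bounded. Let $d=k-1+2\theta$. For $q$ and $J$ as above, the cube of generation $J+1$ containing $y$ has weight at least
\[ \beta^{-(k-1+\theta)J}\beta^{-\theta J}=s_J^d . \]
Hence, for any $J_0$, the projection of $E'$ is covered by cubes $Q$ of generation at least $J_0$ whose weight is at least $(\operatorname{diam}Q)^d$. The maximal cubes of this kind are disjoint, so for them $\sum(\operatorname{diam}Q)^d$ is bounded independently of $J_0$. This shows that $\mathcal{H}^d(E')<\infty$.
\end{proof}

The dimension $k-1$ cannot be lowered here. Let $T$ be one of the hypersurfaces of \cite{Sz21} with an isolated singularity and tangent cone $C\times\R$. Then the neck radius of $T\times\R^{k-1}$ vanishes to finite order along the whole $(k-1)$-dimensional singular set.

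\subsection{Proof of Theorem~\ref{thm:T1}}
It is enough to work in one relatively compact coordinate chart. For $q\in\mathcal{S}$, let $\CC_q=\lim_{t\to0}M_{q,t}$.

\medskip
\noindent{\em Step 1.} We divide $\mathcal{S}$ into pieces to which the results above apply. Fix an integer $l$ and $\theta\in(0,1)$. For each $q\in\mathcal{S}$, choose a linear change of coordinates taking the pair $(g(q),\CC_q)$ to the form $(g_0,C\times\R^k)$. For this cone $C$ choose an admissible $p_0>l$, and let $\delta$ and $\epsilon$ be given by Proposition~\ref{prop:dim}. Let $\mathcal{U}_q$ be the set of pairs, consisting of an inner product and a varifold, which in the new coordinates are at distance less than $\delta/2$ from $g_0$ and $C\times\R^k$ respectively.

Each $\mathcal{U}_q$ is an open neighborhood of $(g(q),\CC_q)$ in a separable metric space. So countably many of the $\mathcal{U}_q$ cover all the pairs $(g(q'),\CC_{q'})$ with $q'\in\mathcal{S}$. If $(g(q'),\CC_{q'})\in\mathcal{U}_q$, then $q'$ is a $\delta$-point in the coordinates chosen for $q$, after a dilation by a sufficiently large integer. It follows that $\mathcal{S}$ is a countable union of sets $E$, each of which satisfies the hypotheses of Proposition~\ref{prop:dim} in suitable coordinates.

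\medskip
\noindent{\em Step 2.} We prove (ii) and (iii). Let $\mathcal{E}_{l,\theta}$ be the union of the corresponding sets $E'$. It has dimension at most $k-1+2\theta$. Each $E\setminus E'$ is the union, over the integers $A\geq1$, of the sets on which $\Lambda_q(t)\leq At^{p_0}$ for all $t\leq1$. By Corollary~\ref{cor:graph}, $\mathcal{S}\setminus\mathcal{E}_{l,\theta}$ is covered by countably many $C^l$ submanifolds of dimension $k$. By Proposition~\ref{prop:expand}, at each of its points the conclusion of (iii) holds for this $l$, with $\Gamma$ the graph of $P$. Therefore
\[ \mathcal{E}=\bigcup_{l\geq1}\bigcap_{i\geq2}\mathcal{E}_{l,1/i} \]
has dimension at most $k-1$, and it satisfies (ii) and (iii).

\medskip
\noindent{\em Step 3.} We deduce (i) by a standard argument. For each $l$ take the union of the $C^l$ submanifolds in (ii), and let $\mathcal{S}'$ be the intersection of these unions. This is a Borel set containing $\mathcal{S}\setminus\mathcal{E}$. It is enough to consider the part of $\mathcal{S}'$ that lies in the graph of a single $C^1$ function $\xi$ over a ball in $\R^k$. Let $Y$ be its projection to the ball.

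Two $k$-dimensional $C^1$ submanifolds have the same tangent plane at $\mathcal H^k$-almost every point of their intersection. So for each $l$, almost all of $Y$ is covered by countably many Borel sets, on each of which $\xi$ agrees with a $C^l$ function. Let $\eta>0$. Using inner regularity and a partition of unity, we find a compact $Y_l\subset Y$ with $|Y\setminus Y_l|\leq2^{-l}\eta$, and a $C^l$ function $\xi_l$ equal to $\xi$ on $Y_l$.

Let $Y_\infty$ be the support of the restriction of Lebesgue measure to $\bigcap_lY_l$. Then $|Y\setminus Y_\infty|\leq\eta$. For $l\leq l'$, the derivatives of $\xi_l$ and $\xi_{l'}$ up to order $l$ agree almost everywhere on $\bigcap_lY_l$, and so by continuity they agree on all of $Y_\infty$. They thus define an infinite jet on the compact set $Y_\infty$ which satisfies Whitney's conditions of every order. By \cite{Whi34}, $\xi$ agrees on $Y_\infty$ with a $C^\infty$ function. Taking a sequence $\eta\to0$ proves (i). \qed

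\begin{thebibliography}{99}

\bibitem{All72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) 95 (1972), 417--491.

\bibitem{AA81} W. K. Allard and F. J. Almgren, Jr., \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. (2) 113 (1981), 215--265.

\bibitem{BDF25} C. Brena, C. De Lellis and F. Franceschini, \emph{$C^\infty$ rectifiability of stationary integral varifolds}, preprint, 2025.

\bibitem{Bru70} Yu. A. Brudnyi, \emph{A multidimensional analog of a theorem of Whitney}, Math. USSR-Sb. 11 (1970), 157--170.

\bibitem{ES24} N. Edelen and G. Sz\'ekelyhidi, \emph{A Liouville-type theorem for cylindrical cones}, arXiv:2301.05967.

\bibitem{FRS20} A. Figalli, X. Ros-Oton and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020), 181--292.

\bibitem{FTW25} B. Firester, R. Tsiamis and Y. Wang, \emph{Uniqueness of cylindrical tangent cones $C_{p,q}\times\mathbb{R}$}, arXiv:2507.22373.

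\bibitem{FZ25} F. Franceschini and W. Zato\'n, \emph{$C^\infty$ partial regularity of the singular set in the obstacle problem}, Anal. PDE 18 (2025).

\bibitem{HaS26} A. Halavati and L. Spolaor, \emph{On cylindrical singularities of minimal hypersurfaces}, arXiv:2610.10754.

\bibitem{HS85} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985), 102--129.

\bibitem{KNS78} D. Kinderlehrer, L. Nirenberg and J. Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978), 86--119.

\bibitem{Kru14} B. Krummel, \emph{Regularity of minimal hypersurfaces with a common free boundary}, Calc. Var. Partial Differential Equations 51 (2014), 525--537.

\bibitem{Liu26} Z. Liu, \emph{On Simon's area-minimizing hypersurfaces with fractal singular sets}, arXiv:2609.31615.

\bibitem{MP26} R. Mazzeo and G. J. Parker, \emph{Nonproduct minimal submanifolds with cylindrical tangent cones}, arXiv:2610.20862.

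\bibitem{NV20} A. Naber and D. Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. 22 (2020), 3305--3382.

\bibitem{Pli72} V. A. Pliss, \emph{On a conjecture of Smale}, Differ. Uravn. 8 (1972), 268--282.

\bibitem{SimGMT} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, Canberra, 1983.

\bibitem{Sim83} L. Simon, \emph{Asymptotics for a class of nonlinear evolution equations, with applications to geometric problems}, Ann. of Math. (2) 118 (1983), 525--571.

\bibitem{Sim93} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.

\bibitem{Sim94} L. Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994), 1--33.

\bibitem{Sim95} L. Simon, \emph{Rectifiability of the singular sets of multiplicity 1 minimal surfaces and energy minimizing maps}, Surveys in differential geometry, Vol. II, Int. Press, 1995, 246--305.

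\bibitem{Sim97} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.

\bibitem{Sim21} L. Simon, \emph{A Liouville-type theorem for stable minimal hypersurfaces}, Ars Inven. Anal. (2021), Paper No. 5.

\bibitem{Sim23} L. Simon, \emph{Stable minimal hypersurfaces in $\mathbb{R}^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\mathbb{R}^\ell$}, Ann. of Math. (2) 197 (2023), 1205--1234.

\bibitem{SW89} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989), 683--691.

\bibitem{SWX25} A. Sun, Z. Wang and J. Xue, \emph{Regularity of cylindrical singular sets of mean curvature flow}, arXiv:2509.01707.

\bibitem{Sz20} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.

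\bibitem{Sz21} G. Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.

\bibitem{Whi34} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934), 63--89.

\bibitem{Won93} R. Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993), 177--184.

\bibitem{Ye26} G. Ye, \emph{Regularity of exact special Lagrangians near stable cylindrical cones}, arXiv:2612.10329.

\end{thebibliography}

\end{document}
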